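\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\arr}{\overleftarrow}
\newcommand{\ul}{\underline}
\newcommand{\mc}{\mathcal}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\tr}{tr}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}

\title{Characterization of the $C^1$-inverse limit stable endomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that a $C^1$-endomorphism of a compact manifold is $C^1$-inverse limit stable if and only if it satisfies Axiom A and the strong transversality condition. Nothing is assumed about the critical set. This proves a conjecture of Berger and Rovella, whose ``if'' part is due to Berger and Kocsard. We also show that the periodic points of an endomorphism are robustly hyperbolic exactly when its chain recurrent set is hyperbolic. Both results rest on a $C^1$ closing lemma which holds for every endomorphism.
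\end{abstract}

\section*{Introduction}

By theorems of Robbin \cite{Ri}, Robinson \cite{Rs} and Ma\~n\'e \cite{Ma88}, the $C^1$-structurally stable diffeomorphisms of a compact manifold $M$ are those which satisfy Axiom A and the strong transversality condition.

For an endomorphism, that is, an arbitrary $C^1$ map $f\colon M\to M$, a single critical point rules out $C^1$-structural stability. A better suited notion involves the \emph{inverse limit} $\arr M_f$, the space of bi-infinite orbits endowed with the shift. The map $f$ is \emph{$C^1$-inverse limit stable} if, for every $g$ which is $C^1$-close to $f$, the shifts on $\arr M_f$ and $\arr M_g$ are conjugate by a homeomorphism close to the inclusion $\arr M_f\hookrightarrow M^\Z$. Such maps may have critical points in their non-wandering set, even persistently.

Berger and Rovella \cite{BR} extended Axiom A and strong transversality to this setting, and conjectured that together they characterize inverse limit stability (see also \cite{Be}). Berger and Kocsard \cite{BK} proved that they are sufficient. As for necessity, Berger and Rovella showed that an inverse limit stable map which satisfies Axiom A also satisfies strong transversality. Axiom A itself was known, by the work of Aoki, Moriyasu and Sumi \cite{AMS}, when the non-wandering set contains no critical point. This gave the conjecture for covering maps \cite{BK}. We prove it in general.

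\begin{theorem}[Main result]\label{main}
For every $C^1$-endomorphism $f$ of a compact manifold, the following are equivalent:
\begin{enumerate}[(a)]
\item $f$ satisfies Axiom A and the strong transversality condition;
\item $f$ is $C^1$-inverse limit stable;
\item for every $g$ $C^1$-close to $f$, the shifts on $\arr M_f$ and $\arr M_g$ are conjugate.
\end{enumerate}
\end{theorem}

The implication $(a)\Rightarrow(b)$ is the theorem of \cite{BK}, which we quote, and $(b)\Rightarrow(c)$ is trivial. We prove $(c)\Rightarrow(a)$.

Axiom A follows in fact from much less. Call $f$ \emph{weakly stable} if all the periodic points of all the maps in a $C^1$-neighborhood of $f$ are hyperbolic.

\begin{theorem}\label{weak}
For every $C^1$-endomorphism $f$ of a compact manifold, the following are equivalent:
\begin{enumerate}[(a)]
\item $f$ is weakly stable;
\item the chain recurrent set $\mc R(f)$ is hyperbolic;
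\item for every $g$ $C^1$-close to $f$, the shifts on the inverse limits of $\Omega(f)$ and $\Omega(g)$ are conjugate.
\end{enumerate}
In this case $\mc R(f)=\Omega(f)=\overline{\Per(f)}$, and so $f$ satisfies Axiom A.
\end{theorem}

For diffeomorphisms, $(a)\Rightarrow(b)$ is due to Aoki \cite{Ao} and Hayashi \cite{Ha}. For endomorphisms it is proved in \cite{AMS} under the additional assumption that, robustly, every non-wandering critical point is a sink.

The first obstacle to removing this assumption is the closing lemma of Pugh \cite{Pu}. Wen extended it to endomorphisms with no critical points \cite{W91} or finitely many \cite{W92}, and Rovella and Sambarino to generic endomorphisms \cite{RS}. Moriyasu \cite{Mo} extended Ma\~n\'e's ergodic closing lemma \cite{Ma82} to maps without critical points. No hypothesis is needed.

\begin{theorem}[Closing lemmas]\label{closing}
Let $f$ be any $C^1$-endomorphism of a compact manifold.
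\begin{enumerate}[(i)]
\item Every $z\in\Omega(f)$ is periodic for maps arbitrarily $C^1$-close to $f$.
\item Every ergodic shift-invariant probability on $\arr M_f$ is the weak$^*$ limit of measures carried by periodic orbits of maps $g_k$ which tend to $f$ in the $C^1$-topology.
\end{enumerate}
\end{theorem}

To prove Theorem \ref{closing} (\S\ref{sec:closing}), we rescale an orbit near a close return and follow the rescaled picture backward in time. Either it becomes empty, and a single jump closes the orbit, or it meets the eventual image of the derivative. Inside that subspace, the linear argument of Mai \cite{Mai} and Wen \cite{W91} applies.

The proof of Theorem \ref{weak} keeps Ma\~n\'e's induction on the index \cite{Ma88}. It requires the estimates of \cite{Li,Ma82} for non-invertible cocycles (\S\ref{sec:split}), and a variant of Ma\~n\'e's creation of homoclinic points \cite{Mah} for orbits which may land on a basic piece from far away (\S\ref{sec:visits}). The induction step uses simultaneous Pliss times and the shadowing lemma of Liao and Gan \cite{Li,Ga}, in the spirit of \cite{BGY,Wa}. Of the deep results on diffeomorphisms, none is used without proof.

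\section{Notations and definitions}

Throughout, $M$ is a compact Riemannian manifold without boundary, $d$ is its distance, and $\End^1(M)$ is the space of $C^1$ maps of $M$ with the $C^1$-topology. The number $L\ge1$ bounds the derivatives of all the maps considered. The letter $C$ denotes constants which may change from line to line.

\subsection{Inverse limits}

We endow $M^\Z$ with the shift $\sigma$ and the distance $d_1(\ul x,\ul y)=\sum_n2^{-|n|}d(x_n,y_n)$. We put
\[\arr M_f=\{\ul x\in M^\Z: f(x_n)=x_{n+1}\ \forall n\},\qquad \arr K=K^\Z\cap\arr M_f\quad(K\subset M).\]
A periodic orbit is also regarded as a periodic orbit of $\sigma$, and the invariant probability on it is a \emph{periodic measure}. It is \emph{hyperbolic} if the derivative over one period has no eigenvalue of modulus $1$ (the eigenvalue $0$ is allowed). Its \emph{index} is the number of eigenvalues of modulus greater than $1$.

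A \emph{$\delta$-pseudo-orbit} is a sequence with $d(f(x_n),x_{n+1})\le\delta$. The set $\mc R(f)$ consists of the points which lie on a periodic $\delta$-pseudo-orbit for every $\delta>0$. It is classical that $f(\mc R(f))=\mc R(f)\supset\Omega(f)$, that these pseudo-orbits can be chosen in $\mc R(f)$, and that $\mc R(f)$ is upper semicontinuous in $f$.

\subsection{Axiom A endomorphisms}

We follow \cite{BR,BK}. A compact set $K=f(K)$ is \emph{hyperbolic} if there is a continuous subbundle $E^s\subset T_KM$ with $Tf(E^s)\subset E^s$, such that $Tf|E^s$ is uniformly contracting and the map induced on $T_KM/E^s$ is invertible and uniformly expanding. Then $E^s$ consists of the vectors whose forward orbit is bounded.

Each $y\in K$ has a local stable manifold $W^s_\eps(y)$, and each $\ul x\in\arr K$ has a local unstable manifold $W^u_\eps(\ul x)$. We view both as discs in $M$. They vary continuously in the $C^1$-topology. The map $f$ satisfies \emph{Axiom A} if $\Omega(f)$ is hyperbolic and equal to $\overline{\Per(f)}$. It satisfies moreover the \emph{strong transversality condition} if $f^n|W^u_\eps(\ul x)$ is transverse to $W^s_\eps(y)$ for all $n\ge0$, $\ul x\in\arr{\Omega(f)}$ and $y\in\Omega(f)$.

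We recall the standard shadowing argument in the form we need.

\begin{lemma}\label{perron}
Let $V_n=E_n\oplus F_n$, $n\in\Z$, be finite dimensional spaces with the max norm, and let $0<\eta<1/2$. Let $A_n\colon V_n\to V_{n+1}$ be linear maps with $A_nE_n\subset E_{n+1}$, $A_nF_n=F_{n+1}$, and $\|A_n|E_n\|$, $\|(A_n|F_n)^{-1}\|\le1-2\eta$. Let $G_n$ be $C^1$ maps from the closed $r$-ball of $V_n$ to $V_{n+1}$, with $\|DG_n-A_n\|\le\eta$ and $|G_n(0)|\le\delta\le\eta r$.

Then there is a unique orbit $u_{n+1}=G_n(u_n)$ in these balls, and $|u_n|\le\delta/\eta$. If the data are periodic, this orbit is periodic and hyperbolic, of index $\dim F_0$. Any two orbit segments defined on $[a,b]$ satisfy
\[|u_n-u'_n|\le(1-\eta)^{\min(n-a,b-n)}\max_k|u_k-u_k'|.\]
\end{lemma}

\begin{proof}
Write the orbit equation as
\[u^E_{n+1}=G_n(u_n)^E,\qquad u_n^F=(A_n|F_n)^{-1}\big(u_{n+1}-(G_n-A_n)(u_n)\big)^F.\]
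The right-hand side is $(1-\eta)$-Lipschitz for the sup norm and couples only neighboring times. This gives existence, uniqueness and both estimates. By uniqueness, no linear cocycle on the segment from $(A_n)$ to $(DG_n(u_n))$ has a non-zero bounded orbit. This gives the hyperbolicity and the index.
\end{proof}

Let $K$ be hyperbolic. Extend $E^s$ continuously to a neighborhood, choose a complement, take adapted norms, and multiply the norm of the complement by a large constant, so that the off-diagonal block of $Tf$ is small. Lemma \ref{perron}, in exponential charts, provides $C$, $\lambda<1$ and a neighborhood $U_0$ of $K$ such that the following hold for $g$ close to $f$ and $\delta$ small.
\begin{itemize}
\item[(S1)] Every finite or infinite $\delta$-pseudo-orbit of $g$ in $U_0$ is $C\delta$-shadowed by an orbit of $g$. If the former is periodic, so is the latter, and its index is the codimension of $E^s$.
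\item[(S2)] Two orbit segments of $g$ defined on $[a,b]$, one of which lies in $U_0$, and which stay $\delta$-close, are $C\lambda^{\min(n-a,b-n)}\delta$-close at time $n$.
\end{itemize}

\begin{lemma}\label{pieces}
Let $K$ be a hyperbolic set with dense periodic points, which contains every periodic orbit lying close enough to it. Then:
\begin{enumerate}[(i)]
\item every bi-infinite orbit lying close enough to $K$ is contained in $K$;
\item $K$ is a finite disjoint union of compact invariant chain transitive sets, called its \emph{pieces}.
\end{enumerate}
\end{lemma}

\begin{proof}
$(i)$ Let $\ul x$ stay $\delta$-close to $K$, and choose periodic points $p_n\in K$ with $d(p_n,x_n)\le2\delta$. They form a $C\delta$-pseudo-orbit. One can also go back from $p_{n+1}$ to $p_n$: run around the orbit of $p_{n+1}$, jump to $f(p_n)$, and follow its orbit. So $p_{-N},\dots,p_N$ is part of a periodic $C\delta$-pseudo-orbit. The periodic orbit which shadows it lies in $K$, and passes $C\lambda^N$-close to $x_0$ by (S2). Hence $x_0\in K$.

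$(ii)$ Let $p,q\in K$ be close periodic points. By (S1), (S2) and $(i)$, some orbit in $K$ is backward asymptotic to the orbit of $p$ and forward asymptotic to that of $q$, and conversely. The chain relation of $f|K$ is closed, so any two close points of $K$ are chain equivalent. The classes are thus open in $K$, finite in number and compact. They are invariant since periodic points are dense.
\end{proof}

\subsection{Perturbations}

Given a sequence $(y_n)$ of period $\tau$, the \emph{error} at time $n$ is $d(f(y_n),y_{n+1})$. The \emph{room} at time $n$ is the minimum of $1$ and of the distances $d(y_n,y_{n'})$, $n'\not\equiv n \bmod\tau$. We use three elementary perturbations. None of them needs $Tf$ to be invertible.
\begin{itemize}
\item[(P1)] If every error is at most $\eps$ times the corresponding room, with $\eps$ small, then $(y_n)$ is an orbit of a map $C\eps$-close to $f$ in $\End^1(M)$. Here $C$ depends only on $f$.
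\item[(P2)] (Franks \cite{Fr}.) Any $\eps$-perturbation of the derivative of $g$ on a finite set is realized by a map which is $C\eps$-close to $g$ and equal to $g$ on this set.
\item[(P3)] Given $C^1$ charts at $x$ and $g(x)$, an arbitrarily small perturbation, supported arbitrarily close to $x$, makes $g$ equal to its affine part near $x$.
\end{itemize}
For (P1), embed $M$ in a Euclidean space, add to $f$ the vectors $y_{n+1}-f(y_n)$ multiplied by bump functions whose radii are a third of the rooms, and retract onto $M$. The other two are obtained with bump functions as well.

We also use the Kupka--Smale theorem for endomorphisms, due to Shub \cite{Sh}: \emph{for a dense set of $g\in\End^1(M)$, all the periodic points are hyperbolic, and $g^n|W^u_\eps(\ul p)$ is transverse to $W^s_\eps(q)$ for all periodic $\ul p$, $q$ and all $n\ge0$.}

\section{Applications of the main theorems}

Condition $(c)$ of Theorem \ref{main} is open. Hence:

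\begin{corollary}
The endomorphisms which satisfy Axiom A and the strong transversality condition form an open subset of $\End^1(M)$.
\end{corollary}

A conjugacy between non-wandering sets lifts to their inverse limits. So Theorem \ref{weak} also applies to the classical notion of $\Omega$-stability.

\begin{corollary}
Every $C^1$-$\Omega$-stable endomorphism, with or without critical points, has a hyperbolic chain recurrent set and satisfies Axiom A.
\end{corollary}

\section{Proof of Main Theorem \ref{main}}

In this section we derive Theorems \ref{weak} and \ref{main} from Theorem \ref{closing} and two propositions. These three statements are proved in \S\S\ref{sec:closing}--\ref{sec:visits}.

\subsection{Properties of weakly stable endomorphisms}

Let $f$ be weakly stable. Let $K_j\subset M$ be the closure of the set of its periodic points of index $j$. Consider all the sequences of periodic orbits of index $j$ of maps $g_k\to f$. Let $\mc P_j\subset\arr M_f$ be the set of their limit points in $M^\Z$, and $\mc M_j$ the set of limits of their periodic measures. The set $\mc P_j$ is compact and invariant, and carries every measure of $\mc M_j$.

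\begin{proposition}\label{split}
There exists $\gamma>0$ with the following property. Over each $\mc P_j$ there are a continuous splitting $T_{x_0}M=E_j(\ul x)\oplus F_j(\ul x)$, with $\dim F_j=j$, $Tf(E_j)\subset E_j$ and $Tf(F_j)=F_j$, continuous norms on $E_j$ and $F_j$, and continuous real functions $\phi_j,\psi_j$, such that:
\begin{enumerate}[(i)]
\item $\|Tf|E_j(\ul x)\|\le e^{\phi_j(\ul x)-\gamma}$ and $\|(Tf|F_j(\ul x))^{-1}\|\le e^{\psi_j(\ul x)-\gamma}$;
\item $\phi_j+\psi_j\le0$;
\item $\int\phi_j\,d\mu\le-\gamma$ and $\int\psi_j\,d\mu\le-\gamma$ for every $\mu\in\mc M_j$;
\item if $i\le j$, then $\phi_j\le\phi_i$ on $\mc P_i\cap\mc P_j$.
\end{enumerate}
\end{proposition}

If $K_i$ is hyperbolic, then $E^s$ has codimension $i$ on it. So the hyperbolic sets $K_i$ are pairwise disjoint, and by (S1) Lemma \ref{pieces} applies to any union of them.

\begin{lemma}\label{cont}
If $K_i$ is hyperbolic and $V$ is a neighborhood of $K_i$, then every periodic orbit of index $i$ of every $g$ close enough to $f$ lies in $V$. In particular $\mc P_i\subset\arr{K_i}$.
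\end{lemma}

\begin{proof}
Take a connected neighborhood of $f$ in which all periodic points are hyperbolic. For each $n$, the number of fixed points of $g^n$ of index $i$ is finite and locally constant there, hence constant. By (S1), each fixed point of $f^n$ of index $i$ gives one of $g^n$, whose orbit lies in $V$ if $g$ is close to $f$, uniformly in $n$. This correspondence is injective by (S2). So it is onto.
\end{proof}

A \emph{visit} of an orbit segment to a set $U$ is a maximal interval of times spent in $U$. Its \emph{length} is its cardinality.

\begin{proposition}\label{visits}
Let $K$ be a union of hyperbolic sets $K_i$, and let $U=\{x:d(x,K)<r_0\}$ with $r_0>0$ small enough.
\begin{enumerate}[(i)]
\item There exist $s$, $C$ and $\theta<1$ such that, in every finite orbit segment of $f$ with $\nu$ visits to $U$ and for every $\ell\ge1$, at most $s+C\theta^\ell\nu$ visits have length at least $\ell$.
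\item If every forward orbit of $f$ eventually stays in $U$, then $\mc R(f)\subset\overline U$.
\end{enumerate}
\end{proposition}

\subsection{Hyperbolicity of the closure of the periodic points}

\begin{proposition}\label{Kj}
If $f$ is weakly stable, then every $K_j$ is hyperbolic.
\end{proposition}

\begin{proof}
We argue by decreasing induction on $j$. Suppose that $K_i$ is hyperbolic for every $i>j$. Put $K=\bigcup_{i>j}K_i$, which may be empty, and write $\phi,\psi$ for $\phi_j,\psi_j$.

\paragraph{Step 1: an ergodic probability $\mu$ on $\mc P_j$ with $\mu(\arr K)=0$ satisfies $\int\phi\,d\mu\le-\gamma$.}
By Theorem \ref{closing}, $\mu\in\mc M_i$ for some $i$. By Lemma \ref{cont}, $i\le j$. We conclude by $(iii)$ and $(iv)$ of Proposition \ref{split}.

\paragraph{Step 2: a limit $\mu$ of periodic measures of $f$ of index $j$ satisfies $\mu(\arr K)=0$.}
Let $U$ be as in Proposition \ref{visits}. A periodic orbit of index $j$ and period $\tau$ is not contained in $U$. Apply Proposition \ref{visits}$(i)$ to a number of periods tending to infinity: each period contains at most $C\theta^l\tau$ visits of length at least $l$. So the periodic measure of the open set $\{\ul x: x_1,\dots,x_\ell\in U\}$ is at most $\sum_{l\ge\ell}C\theta^l$. This set contains $\arr K$, and $\ell$ is arbitrary.

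\paragraph{Step 3: good times.}
Let $\ul p$ be a periodic orbit of $f$ of index $j$. Put
\[\Phi(a,b)=\sum_{a\le n<b}\phi(\sigma^n\ul p),\qquad\Psi(a,b)=\sum_{a\le n<b}\psi(\sigma^n\ul p).\]
Both sums are negative over a period. A time $t$ is \emph{$u$-good} if $\Psi(a,t)\le0$ for all $a\le t$. It is \emph{good} if moreover $\Phi(t,b)\le0$ for all $b\ge t$. We make two remarks.
\begin{itemize}
\item For any $k$, a time $t\le k$ which maximizes $\Psi(t,k)$ is $u$-good.
\item If $k$ is $u$-good, a time $t\ge k$ which maximizes $\Phi(k,t)$ is good. Indeed $\Phi(t,b)\le0$ for $b\ge t$. For $k\le a\le t$ we have $\Psi(a,t)\le-\Phi(a,t)\le0$, and for $a<k$ we add $\Psi(a,k)\le0$.
\end{itemize}
So good times exist. We claim that if $t<t'$ are consecutive good times, then some $k\in(t,t']$ satisfies
\begin{equation}\label{gap}
\Psi(t,k)\ge-\max|\psi|\qquad\text{and}\qquad\Phi(k,t')\ge0.
\end{equation}
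Let $k$ be the first $u$-good time after $t$. A maximizer $t_1\le k-1$ of $\Psi(\cdot,k-1)$ is $u$-good, so $t_1\le t$, and $\Psi(t,k-1)=\Psi(t_1,k-1)-\Psi(t_1,t)\ge0$. A maximizer $t_2\ge k$ of $\Phi(k,\cdot)$ is good, so $t_2\ge t'$, and $\Phi(k,t')=\Phi(k,t_2)-\Phi(t',t_2)\ge0$. This proves \eqref{gap}.

\paragraph{Step 4: shadowing.}
A \emph{string} is a segment $\sigma^t\ul p,\dots,\sigma^{t'}\ul p$ as above, where $t<t'$ are good times, not necessarily consecutive. Suppose that two strings are such that each one ends $\delta$-close, for $d_1$, to the beginning of the other. We claim that, for $\delta$ small independently of the strings, their concatenation is $C\delta$-shadowed by a periodic orbit of $f$ of index $j$.

Along each string put
\[h_n=\exp\max\big(\Phi(t,n),\Psi(n,t')\big).\]
Then $h_n\le1$ and $h_t=h_{t'}=1$. The two sequences inside the maximum have increments $\phi$ and $-\psi$, and $\phi\le-\psi$. Hence $e^{\phi}\le h_{n+1}/h_n\le e^{-\psi}$, the functions being evaluated at $\sigma^n\ul p$. Let $(w_n)$ be the periodic pseudo-orbit of $M$ given by the concatenation, and put
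\[G_n(u)=h_{n+1}^{-1}\exp_{w_{n+1}}^{-1}\circ f\circ\exp_{w_n}(h_nu).\]
Inside a string, $G_n(0)=0$ and $DG_n(0)$ preserves $E_j\oplus F_j$. By Proposition \ref{split}$(i)$, it contracts $E_j$ by $e^{-\gamma}$ and expands $F_j$ by $e^\gamma$. At the junctions $h_{n+1}=1$, so $|G_n(0)|\le C\delta$, and the same properties of $DG_n(0)$ hold up to an error which tends to $0$ with $\delta$. As $h_n\le1$ and $h_n/h_{n+1}$ is bounded, the maps $DG_n$ are equicontinuous. The claim follows from Lemma \ref{perron}.

\paragraph{Step 5: the gaps between consecutive good times are bounded.}
Otherwise there are strings $\ul x^m,\dots,\sigma^{n_m}\ul x^m$ between consecutive good times, with $n_m\to\infty$. Let $k_m$ be given by \eqref{gap}. After extraction, $\ul x^m$ and $\sigma^{n_m}\ul x^m$ converge, and
\[\frac1{n_m}\sum_{0\le n<k_m}\delta_{\sigma^n\ul x^m}\to\mu',\qquad\frac1{n_m}\sum_{k_m\le n<n_m}\delta_{\sigma^n\ul x^m}\to\mu''.\]
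These are invariant measures on $\mc P_j$ with $\int\psi\,d\mu'\ge0$ and $\int\phi\,d\mu''\ge0$. Their sum $\mu$ is a probability.

Fix $m_0$ large, and a string going from $\sigma^{n_{m_0}}\ul x^{m_0}$ back to $\ul x^{m_0}$ along this periodic orbit. Apply Step 4 to this fixed string and the $m$-th one. Letting $m\to\infty$ and then $m_0\to\infty$, we see that $\mu$ is a limit of periodic measures of $f$ of index $j$. By Step 2, $\mu''(\arr K)=0$. By Step 1 and the ergodic decomposition, $\int\phi\,d\mu''\le-\gamma\,\mu''(\mc P_j)$. So $\mu''=0$ and $\int\psi\,d\mu\ge0$. Since $\mu\in\mc M_j$, this contradicts Proposition \ref{split}$(iii)$.

\medskip
By Step 5, the sums $\Phi(a,b)$ and $\Psi(a,b)$ are bounded from above, uniformly in $a\le b$ and $\ul p$. Thus $E_j$ is uniformly contracted and $F_j$ is uniformly expanded over the periodic orbits of index $j$, and so over their closure in $\mc P_j$. This closure projects onto $K_j$. On it, $E_j(\ul x)$ is the set of vectors with bounded forward orbit, so it depends only on $x_0$, and continuously by compactness. Hence $K_j$ is hyperbolic.
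\end{proof}

\subsection{Proof of Theorem \ref{weak}}\label{sec:weak}

\paragraph{$(a)\Rightarrow(b)$.}
By Proposition \ref{Kj}, $K=\bigcup_jK_j=\overline{\Per(f)}$ is hyperbolic. By Theorem \ref{closing} and Lemma \ref{cont}, every invariant probability on $\arr M_f$ is carried by $\arr K$. So every invariant probability on $M$ is carried by $K$.

Let $U$ be as in Proposition \ref{visits}. Consider an orbit segment which spends $n\ge1$ times outside $U$. It has at most $n+1$ visits. Delete the $s$ longest ones. By Proposition \ref{visits}$(i)$, the others have total length at most $\sum_\ell C\theta^\ell(n+1)$. We are left with at most $s+1$ orbit segments, whose total length is between $n$ and $Cn$. If $n$ could be arbitrarily large, the uniform measures on these unions of segments would accumulate on an invariant probability giving mass at least $1/C$ to the closed set $M\setminus U$. This is impossible.

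So every forward orbit eventually stays in $U$, and $\mc R(f)\subset\overline U$ by Proposition \ref{visits}$(ii)$. Letting $r_0\to0$ gives $\mc R(f)=K$. This also proves the last assertion of the theorem.

\paragraph{$(b)\Rightarrow(c)$.}
This is the usual argument. By (S1), periodic points are dense in $K=\mc R(f)$, hence in $\arr K$, and Lemma \ref{pieces} applies. Fix a small closed neighborhood $V$ of $K$. For $g$ close to $f$, shadowing in both directions gives a bijection between $\arr K$ and the set of bi-infinite $g$-orbits in $V$. By (S2) it is a conjugacy, so periodic orbits are dense in the latter set. As $\Omega(g)\subset\mc R(g)\subset V$, that set is the inverse limit of $\Omega(g)$.

\paragraph{$(c)\Rightarrow(a)$.}
By the Kupka--Smale theorem, some map near $f$ has countably many periodic points. By conjugacy, so does every map near $f$. Suppose that one of them has a non-hyperbolic periodic point. By (P2) we can turn an eigenvalue of modulus $1$ into a root of unity. By (P3) we can then make the map linear along this orbit. This creates an arc of periodic points, a contradiction.\qed

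\subsection{End of the proof of Theorem \ref{main}}

Assume $(c)$, and let $\mc U$ be an open neighborhood of $f$ in which all the inverse limits are conjugate. The last paragraph shows that every map in $\mc U$ is weakly stable. By Theorem \ref{weak}, $f$ satisfies Axiom A and $K:=\Omega(f)=\mc R(f)$.

Under $(b)$, strong transversality now follows from \cite{BR}. We adapt the argument given there, so as not to assume that the conjugacies are close to the inclusion.

Let $g\in\mc U$, and let $\ul p,\ul q\in\arr M_g$ be periodic, of indices $u(\ul p)$ and $u(\ul q)$. The unstable set of $\ul p$ in $\arr M_g$ is a countable union of compact discs of dimension $u(\ul p)$. By the countable sum theorem, its topological dimension is $u(\ul p)$. So conjugacies preserve indices. Let $H_g(\ul p,\ul q)\subset\arr M_g$ be the intersection of the unstable set of $\ul p$ with the stable set of $\ul q$. If $g$ is Kupka--Smale, it is a countable union of compact subsets of manifolds of dimension $u(\ul p)-u(\ul q)$. By conjugacy, for every $g\in\mc U$,
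\begin{equation}\label{dim}
H_g(\ul p,\ul q)=\varnothing\qquad\text{or}\qquad\dim H_g(\ul p,\ul q)\le u(\ul p)-u(\ul q).
\end{equation}

Suppose that $f^n|W^u_\eps(\ul x)$ is not transverse to $W^s_\eps(y)$ at a point $z_0$. Let $\ul z$ be the orbit through $z_0$ whose past follows $\ul x$. By hyperbolicity $\ul z\notin\arr K$, so $z_k\notin K$ for all sufficiently negative $k$. Moving the initial time backward preserves non-transversality. So does replacing $n$ by the first time $k$ such that $z_k\in K$, if $k\le n$, and $y$ by $z_k$. We may thus assume that $n\ge2$, that $z_0,\dots,z_{n-1}\notin K$, and that $z_0$ and $z_n$ are interior points of the local manifolds.

The points $z_0,\dots,z_{n-1}$ are not chain recurrent. So there are small disjoint balls $B_k\ni z_k$, $0\le k\le n$, such that $B=\bigcup_{k<n}B_k$ is disjoint from $K$, and no orbit of $f$ goes in positive time from $B$ to $B_0$ or from $B_n$ to $B$. A perturbation supported in $B$ therefore preserves the backward orbits of the points of $B_0$ and the forward orbits of the points of $B_n$.

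Choose periodic orbits $\ul p,\ul q\in\arr K$ with $\ul p$ close to $\ul x$ and $q_n$ close to $y$. Near $z_0$, compose $f$ on the right with a diffeomorphism $C^1$-close to the identity which sends a piece of $W^u_\eps(\ul p)$ onto a neighborhood of $z_0$ in $W^u_\eps(\ul x)$. Near $z_{n-1}$, compose it on the left with one which sends a neighborhood of $z_n$ in $W^s_\eps(y)$ into $W^s_\eps(q_n)$. We obtain a non-transverse orbit segment from $W^u_\eps(\ul p)$ to $W^s_\eps(q_n)$.

By (P3), we make the map linear along this segment, in charts in which these two manifolds are linear subspaces. For the resulting map $g\in\mc U$, the set $H_g(\ul p,\ul q)$ contains a copy of a neighborhood of $0$ in the kernel of a non-surjective linear map $\R^{u(\ul p)}\to\R^{u(\ul q)}$. This contradicts \eqref{dim}.\qed

\section{Proof of Theorem \ref{closing}}\label{sec:closing}

In this section $f$ is an arbitrary endomorphism.

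\subsection{A linear lemma}

The following is a version of the transition lemmas of Mai and Wen \cite{Mai,W91}.

\begin{lemma}\label{linear}
Let $I$ be a Euclidean space with distance $d$. Let $(|\cdot|_n)_{n\ge n_0}$ be arbitrary norms on $I$, with distances $d_n$. Let $X\subset I$ be closed and non-empty, and let $0<\eps\le d(0,X)$. Then there exist $N\ge n_0$ and points $c_N=0,c_{N-1},\dots,c_{n_0-1}$ of $I\setminus X$ such that
\[d(c_{n_0-1},X)<\eps\qquad\text{and}\qquad|c_{n-1}-c_n|_n\le\eps\,d_n(c_n,X)\quad(n_0\le n\le N).\]
\end{lemma}

\begin{proof}
Let $F$ be a subspace. Say that $v\in I$ is \emph{$F$-reachable} if, for every $\eta>0$, there are finite families $(v_n)$, with arbitrarily large smallest index, such that for the Euclidean distance:
\begin{enumerate}[(1)]
\item $\sum v_n$ is within $\eta$ of $v$;
\item the sum of every subfamily is within $\eta$ of the strip $F+[0,1]v$;
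\item for each $n$, the ball $\{w:|w|_n\le|v_n|_n\}$ lies within $\eta$ of $F$.
\end{enumerate}
We construct a flag $0=F_0\subset F_1\subset\dots\subset I$, with $\dim F_i=i$, such that every vector of $F_{i+1}$ is $F_i$-reachable.

Suppose that $F=F_i\ne I$ is constructed. Every vector of $F$ is $F$-reachable, trivially if $i=0$ and by induction otherwise. Choose $w_n$ maximizing $d(w,F)/|w|_n$, normalized by $d(w_n,F)=1$. The ball $\{|w|_n\le|w_n|_n\}$ lies within $1$ of $F$. The projections of the $w_n$ on $F^\perp$ accumulate on a unit vector $e$. Put $F_{i+1}=F\oplus\R e$.

Let $v\in F+te$. Take $\ell\ge|t|/\eta$ large indices $n$ for which the projection of $w_n$ is very close to $e$, and put $v_n=(t/\ell)w_n$. These vectors satisfy (3), they satisfy (2) with $\eta/2$, and $v-\sum v_n$ is within $\eta/2$ of a vector $v'\in F$. Add a family for $v'$ and $\eta/2$, with larger indices. This shows that $v$ is $F$-reachable.

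Now let $i$ be such that $d(F_i,X)\ge\eps>d(F_{i+1},X)$. Translate $F_i$ inside $F_{i+1}$ toward a point at distance less than $\eps$ from $X$, and stop when its distance to $X$ first reaches a value $\delta\in(0,\eps)$ close enough to $\eps$. This gives $v\in F_{i+1}$ with
\[d(v,X)<\eps\qquad\text{and}\qquad d(F_i+[0,1]v,X)\ge\delta.\]
Take a family $(v_n)$ for $v$, completed by zeros, with $\eta+\eta/\eps<\delta$ and $\eta<\eps-d(v,X)$. Put $c_n=\sum_{l>n}v_l$. By (2) and (3), the closed $d_n$-ball of center $c_n$ and radius $|v_n|_n/\eps$ misses $X$. By (1) and (2), $0<d(c_{n_0-1},X)<\eps$.
\end{proof}

\subsection{Closing a tight segment}

The \emph{gap} of an orbit segment $x_0,\dots,x_T$ is $r=d(x_0,x_T)$. The segment is \emph{$\rho$-tight} if $r>0$ and $d(x_i,x_{i'})\ge r/2$ whenever $i\ne i'$ and $x_i,x_{i'}\in B(x_T,\rho r)$.

\begin{lemma}\label{tight}
An orbit segment of distinct points, with gap at most $r$, contains a $\rho$-tight subsegment with gap at most $r$ whose last point is within $2\rho r$ of the original last point.
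\end{lemma}

\begin{proof}
If the segment is not tight, it contains a subsegment whose gap is less than $r/2$ and whose last point is within $\rho r$ of the previous one. Repeat. The process stops since there are finitely many subsegments.
\end{proof}

\begin{proposition}\label{close}
Consider a sequence of $\rho$-tight segments $x_0,\dots,x_T$ with gaps $r$, along which $\rho\to\infty$, $r\to0$, and $x_T$ tends to a non-periodic point $z$. Let $\eps\in(0,1/4)$ be small. Then, along a subsequence, there are times $m\in[0,T)$ with $d(x_m,x_T)=O(r)$, and maps $C\eps$-close to $f$ having an orbit $(y_n)$ of period $T-m$ with $d(y_n,x_n)=O(r)$ uniformly for $m<n\le T$. The constant $C$ depends only on $f$.
\end{proposition}

\begin{proof}
As $z$ is not periodic, $T\to\infty$. After extraction, $x_{T-n}\to z_n$ for every $n\ge0$. We have $z_0=z$ and $f(z_n)=z_{n-1}$, so the points $z_n$ are distinct and non-periodic. Put
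\[V_n=T_{z_n}M,\qquad A_n=T_{z_n}f\colon V_n\to V_{n-1},\qquad B_n=A_1\cdots A_n\colon V_n\to V_0.\]
Near $z_n$ we work in the exponential chart. After a further extraction, for every $n$ the sets
\[\big\{(x_i-x_{T-n})/r:\ 0\le i<T-n,\ x_i\text{ in the chart}\big\}\subset V_n\]
converge, in the sense of Kuratowski, to a closed and possibly empty set $X_n$. Since $f$ is $C^1$,
\[A_nX_n\subset X_{n-1}.\]
The set $X_0$ contains a unit vector. By tightness, its points are at distance at least $1/2$ from each other and from $0$.

\paragraph{Case 1: some $X_N$ is empty.}
Take $N\ge1$ minimal. There are times $i\le T-N$ with $d(x_i,x_{T-N+1})=O(r)$, and $T-i\to\infty$ because $z_{N-1}$ is not periodic. Repeat $x_i,\dots,x_{T-N}$ periodically. The only error is at time $T-N$, and it is $O(r)$. As $X_N=\varnothing$, the room at this time, divided by $r$, tends to infinity. So (P1) applies. The conclusion holds with $m=i+N-1$.

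\paragraph{Case 2: no $X_n$ is empty.}
The images $B_nV_n$ decrease, so they are equal to a fixed subspace $I$ for $n\ge n_0\ge1$. The set $X=X_0\cap I$ contains $B_nX_n$ for $n\ge n_0$, so it is non-empty. For $n\ge n_0$ endow $I$ with the norm
\[|v|_n=\min\{|u|:u\in V_n,\ B_nu=v\}.\]
Let $(c_n)$ be given by Lemma \ref{linear}, and put $c_n=c_{n_0-1}$ for $0\le n<n_0$. For $1\le n\le N$, let $e_n\in V_n$ have minimal norm among the solutions of $B_ne_n=c_{n-1}-c_n$. Define
\[u_N=0,\qquad u_{n-1}=A_n(u_n+e_n).\]
Then $B_nu_n=c_n\in I\setminus X$, so $u_n\notin X_n$. For $n\ge n_0$ we have $d(u_n,X_n)\ge d_n(c_n,X)$, and for $n<n_0$ we have $e_n=0$. In all cases $|e_n|\le\eps\,d(u_n,X_n)$. Finally, $u_0$ is within $\eps$ of a point $\lim(x_m-x_T)/r$ of $X_0$, and $T-m\to\infty$.

Put $y_{T-n}=x_{T-n}+ru_n$ for $0\le n\le N$, and $y_i=x_i$ for $m<i<T-N$. Extend this sequence with period $T-m$. Errors occur only at the times $T-n$, $0\le n\le N$, and the corresponding points stay far from each other.
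\begin{itemize}
\item For $n\ge1$, the error is at most $Lr|e_n|+o(r)$ and the room is at least $r\,d(u_n,X_n)-o(r)$, where $d(u_n,X_n)>0$.
\item For $n=0$, the error is at most $L\eps r+o(r)$. By tightness, and since $x_m$ has been left out, the room is at least $r/4-o(r)$.
\end{itemize}
So every error is eventually at most $5L\eps$ times the room, and (P1) applies.
\end{proof}

\subsection{Proof of the closing lemmas}

\paragraph{Proof of $(i)$.}
Let $z\in\Omega(f)$ be non-periodic. There are orbit segments both of whose ends tend to $z$. If such a segment contains a point twice, its last point is periodic. Otherwise we apply Lemma \ref{tight} with $\rho=r^{-1/2}$, where $r$ is the gap, and then Proposition \ref{close}. In both cases we find maps $g_k\to f$ with periodic points tending to $z$. Conjugating $g_k$ by diffeomorphisms which tend to the identity makes $z$ periodic.

\paragraph{Proof of $(ii)$.}
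Let $\mu$ be ergodic and not periodic. The set $\{\ul x:x_0\in\Per(f)\}$ is forward invariant. If it had full measure, almost every orbit would be periodic. So it has measure zero. Fix a compact set $Q\subset M\setminus\Per(f)$ such that $\alpha=\mu\{x_0\in Q\}>0$.

Let $k\ge1$. There is $D_k$ such that, for every small $r$, the manifold has a finite partition into cells of diameter at most $r$, with each ball of radius $2kr$ meeting at most $D_k$ cells. Fix a distance defining the weak$^*$ topology. By Birkhoff's theorem, there is $n_k\ge k$ such that the set
\[G_k=\Big\{\ul x:\ \frac1n\sum_{0\le i<n}\delta_{\sigma^{-i}\ul x}\text{ is $1/k$-close to $\mu$ for every }n\ge n_k\Big\}\]
has measure greater than $1-\alpha/D_k$. Choose $r=r_k\le k^{-4}$ so small that
\begin{equation}\label{noreturn}
d(x,f^n(x))>\sqrt r\qquad\text{whenever }d(x,Q)\le\sqrt r\text{ and }1\le n\le n_k.
\end{equation}

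Take a $\mu$-typical orbit $\ul x$. Its points are distinct. For each large time $b$ with $x_b\in Q$, let $a\ge0$ be the previous time spent in the cell of $x_b$. By Lemma \ref{tight}, some $k$-tight segment with gap at most $r$ ends at a time $t(b)\in(a,b]$ such that $d(x_{t(b)},x_b)\le2kr$. The time $b$ is determined by $t(b)$ and by the cell of $x_b$. So $b\mapsto t(b)$ is at most $D_k$-to-one, and its image has lower density at least $\alpha/D_k$. Hence $\sigma^{t(b)}\ul x\in G_k$ for some $b$.

We have found $k$-tight segments with gaps at most $r_k$, whose last points are $2kr_k$-close to $Q$ and have a past in $G_k$. After extraction these last points converge in $Q$, so Proposition \ref{close} applies. By \eqref{noreturn}, the period $T-m$ exceeds $n_k$ for $k$ large. By the definition of $G_k$, the periodic measures of the orbits $(y_n)$ tend to $\mu$. As $\eps$ is arbitrarily small, $(ii)$ follows.\qed

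\section{Proof of Proposition \ref{split}}\label{sec:split}

\subsection{Robustly hyperbolic periodic cocycles}

Let $A_i\colon V_i\to V_{i+1}$, $i\in\Z/\tau\Z$, be linear maps of norm at most $L$ between Euclidean spaces of dimension $q=\dim M$. Put $A^n_i=A_{i+n-1}\cdots A_i$. This cocycle is \emph{$\eps$-robust} if every cocycle $(A_i')$ with $\|A'_i-A_i\|\le\eps$ has a hyperbolic product over the period. By connectedness, all these cocycles have the same index.

Let $V_i=E_i\oplus F_i$ be the splitting into stable and unstable spaces. For $\kappa>0$ put
\[a_n(i)=\max\big(\|A^n_i|E_i\|,\kappa^n\big),\qquad b_n(i)=\max\big(\|(A^n_i|F_i)^{-1}\|,\kappa^n\big).\]
Both are submultiplicative. The truncation by $\kappa^n$ will keep their logarithms continuous at the critical points. For invertible cocycles with bounded inverses, the next lemma is \cite[Lemma II.3]{Ma82}.

\begin{lemma}\label{cocycle}
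There exist $C$, $\kappa,\lambda\in(0,1)$ and $m\ge1$, depending only on $q,L,\eps$, such that for every $\eps$-robust cocycle:
\begin{enumerate}[(i)]
\item the projections of $E_i\oplus F_i$ have norm at most $C$, and $b_1\le C$;
\item $a_nb_n\le C\lambda^n$ for every $n$, and $a_mb_m\le e^{-1}$;
\item $\sum_i\log a_m(i)\le-\tau$ and $\sum_i\log b_m(i)\le-\tau$.
\end{enumerate}
\end{lemma}

\begin{proof}
\textbf{Angles.} Let $P=A_i^\tau$ and $\eps_1=\min(1/2,\eps/L)$. The map $(1+\Theta)P$ is hyperbolic whenever $\|\Theta\|\le\eps_1$. If $|v-Pv|\le\eps_1|Pv|$ for some $v\ne0$, a rank one $\Theta$ would give $(1+\Theta)Pv=v$. Hence $\|(1-P)^{-1}\|\le1+1/\eps_1$.

Taking $\Theta$ scalar shows that the spectrum of $P$ avoids a fixed annulus around the unit circle. The map $\zeta\mapsto(1-\zeta)^{-1}$ sends this circle to the line $\mathrm{Re}=1/2$. So $(1-P)^{-1}$ lies in a fixed compact set of matrices with no eigenvalue on this line. The spectral projections for the two half-planes are continuous on that set, hence bounded. They are the projections of $E_i\oplus F_i$.

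Consequently there is $\eps_2>0$ such that changing the blocks $A_i|E_i$ and $A_i|F_i$ by at most $\eps_2$ changes $A_i$ by at most $\eps/2$. Under such a change the first block remains stable and the second remains unstable, and in particular invertible. So $\|(A_i|F_i)^{-1}\|\le1/\eps_2$.

Fix $\kappa$ with $\kappa\max(L,1/\eps_2)\le1/2$, and so small that replacing each $Y=A_i|E_i$, or each $Y=(A_i|F_i)^{-1}$, by
\[(1+\kappa)(1+\Theta)(Y+\kappa O),\qquad\|\Theta\|\le\kappa,\quad\|O\|\le1,\]
is such a change. Put $\lambda=(1+\kappa)^{-1/2}$. We have proved $(i)$.

\textbf{Products over the period.} Cut a period into $\ell$ consecutive intervals $[i_k,i_k+n_k)$. We claim that
\begin{equation}\label{prod}
\prod_ka_{n_k}(i_k)\le C^\ell\lambda^{2\tau}\qquad\text{and}\qquad\prod_kb_{n_k}(i_k)\le C^\ell\lambda^{2\tau}.
\end{equation}
We treat $a$, assuming $E_i\neq0$. The proof for $b$ is the same with time reversed.

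We can choose maps $O_i$ of norm at most $1$ such that the product $Y_k$ of the maps $A_i|E_i+\kappa O_i$ over the $k$-th interval has norm at least $a_{n_k}(i_k)$. Indeed, either $O_i=0$ works, or we take $O_i=\pm J_i$ with $J_i$ isometries. The average of the products over all choices of signs, weighted by the product of the signs, is $\kappa^{n_k}$ times an isometry. So some choice of signs gives a norm at least $\kappa^{n_k}$.

If $\|\Theta_k\|\le\kappa$, then $|\tr\prod_k(1\pm\Theta_k)Y_k|\le q\lambda^{2\tau}$ for all signs. The same weighted average gives $|\tr\prod_k\Theta_kY_k|\le q\lambda^{2\tau}$. Take unit vectors with $Y_kv_k=\|Y_k\|w_k$, and $\Theta_k=\kappa\langle w_k,\cdot\rangle v_{k+1}$, with cyclic indices. The trace is then $\kappa^\ell\prod_k\|Y_k\|$. This proves \eqref{prod}.

Let $P^s=P|E_i$ and $P^u=P|F_i$. By \eqref{prod} with $\ell=1$, the map $\lambda^{-\tau}P^s$ is bounded, and its spectral radius is at most $\lambda$. So its powers are uniformly bounded. Arguing likewise for $P^u$, we get
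\begin{equation}\label{powers}
\|(P^s)^k\|\le C\lambda^{k\tau},\qquad\|(P^u)^{-k}\|\le C\lambda^{k\tau}\qquad(k\ge0).
\end{equation}

\textbf{Domination.} Multiply every $A_i|E_i$ by $1+\kappa$. The new cocycle is $\eps/2$-robust. At time $0$, its stable block over the period is $\tilde P^s=\lambda^{-2\tau}P^s$, which is bounded by \eqref{prod}. Let $\Gamma\colon F_0\to E_0$ have a small fixed norm, and let $\pi^u$ be the projection onto $F_0$. Compose the map arriving at $V_0$ with the shear
\[1+\big(\Gamma-\tilde P^s\,\Gamma\,(P^u)^{-1}\big)\pi^u.\]
The result is $\eps/4$-robust. It has the same stable spaces, and its unstable space at time $0$ is the graph of $\Gamma$. At time $n<\tau$, its unstable space is therefore the graph of
\[\lambda^{-2n}(A^n_0|E_0)\,\Gamma\,(A_0^n|F_0)^{-1}.\]
This map is bounded, by the estimate on angles. Taking $\Gamma$ of rank one gives
\[\|A^n_0|E_0\|\,\|(A^n_0|F_0)^{-1}\|\le C\lambda^n\]
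for $n<\tau$, and then for all $n$ by \eqref{powers}. Time $0$ plays no special role. With the choice of $\kappa$, we obtain $a_nb_n\le C\lambda^n$.

\textbf{Choice of $m$.} Let $\tau\ge m_0$. Apply \eqref{prod} to $l=\lfloor\tau/m_0\rfloor$ intervals of length $m_0$ and a remainder, on which $a\ge\kappa^{m_0}$. Averaging over the starting time gives
\[\frac1\tau\sum_i\log a_{m_0}(i)\le2\log C+2m_0\log\lambda+\frac{m_0|\log\kappa|}{l}.\]
Fix $m_0$, and then $\tau_0$, so that the right-hand side is at most $-1$ when $\tau\ge\tau_0$. By submultiplicativity, the mean of $\log a_m$ is then at most $-1$ for every multiple $m$ of $m_0$. When $\tau<\tau_0$, \eqref{powers} gives $a_m\le e^{-1}$ for $m$ large. The same holds for $b$. So every large multiple $m$ of $m_0$ satisfies $(ii)$ and $(iii)$.
\end{proof}

\subsection{Passing to the limit}

By (P2), there is $\eps>0$ such that the derivative cocycle along any periodic orbit of any map close to $f$ is $\eps$-robust. Taking limits, we obtain along the orbit of each $\ul x\in\mc P_j$ an invariant splitting $E\oplus F$, with $\dim F=j$, which satisfies $(i)$ and $(ii)$ of Lemma \ref{cocycle}.

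Let $E'\oplus F'$ be another splitting along the same orbit with these two properties, possibly of other dimensions. If $v\notin E'$, then $|Tf^nv|\ge c/b'_n$ for some $c>0$, so $|Tf^nv|/a_n'\to\infty$. Hence $E\not\subset E'$ implies $a_n/a_n'\to\infty$, and symmetrically. So one of $E,E'$ contains the other. If $E=E'$, then at time $-n$ the space $F'$ is the graph of a bounded map from $F$ to $E$. Pushing forward and using $(ii)$ gives $F'=F$.

Thus the splitting $E_j\oplus F_j$ is unique. It is therefore continuous on $\mc P_j$, and it is the limit of the splittings along any sequence of periodic orbits of index $j$ which approximates $\ul x$. Moreover $E_j\subset E_i$ on $\mc P_i\cap\mc P_j$ when $i\le j$. Put
\[\gamma=\frac1{4m},\qquad\phi_j=\frac1m\log a_m+2\gamma,\qquad\psi_j=\frac1m\log b_m+2\gamma.\]
These functions are continuous. Properties $(ii)$, $(iii)$ and $(iv)$ of Proposition \ref{split} follow from Lemma \ref{cocycle} and from the above.

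It remains to define the norms. Let $S_n$ denote Birkhoff sums for $\sigma$. Cut $[0,n)$ into blocks of length $m$ in the $m$ possible ways, and average. Submultiplicativity gives $a_n\le Ce^{S_n(\phi_j-2\gamma)}$. So the series
\[\|v\|=\sum_{n\ge0}e^{-S_n(\phi_j-\gamma)(\ul x)}\,|Tf^nv|,\qquad v\in E_j(\ul x),\]
converges uniformly, and $\|Tfv\|\le e^{\phi_j(\ul x)-\gamma}\|v\|$. The norm on $F_j$ is defined in the same way, with $\psi_j$ and backward iterates.\qed

\section{Proof of Proposition \ref{visits}}\label{sec:visits}

We may assume $K\ne\varnothing$. Let $s$ be the number of its pieces, and put $\Delta(x)=d(x,K)$. Note that $\Delta(f(x))\le L\Delta(x)$. For $r_0$ small, $\overline U$ is a disjoint union of neighborhoods of the pieces, and an orbit segment in $\overline U$ stays near a single piece.

Every orbit segment $x_a,\dots,x_b$ in $\overline U$ satisfies
\begin{equation}\label{deep}
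\Delta(x_n)\le C\lambda^{\min(n-a,b-n)}\max\big(\Delta(x_a),\Delta(x_b)\big).
\end{equation}
To see this, prolong the segment at both ends by orbits in $K$, and shadow the resulting pseudo-orbit. The shadowing orbit lies in $K$ by Lemma \ref{pieces}, and (S2) gives \eqref{deep}.

\subsection{There is no cycle of excursions}

An \emph{$(r,R)$-excursion} from a piece $\Lambda$ to a piece $\Lambda'$ is an orbit segment $x_0,\dots,x_T$, not contained in $U$, such that:
\begin{itemize}
\item $d(x_0,\Lambda)\le r$, $d(x_T,\Lambda')\le r$, and $\Delta(x_n)>r$ for $0<n<T$;
\item $\Delta(x_n)>Rr$ outside the first and the last visits to $U$.
\end{itemize}
A \emph{cycle} is a family of such excursions from $\Lambda_l$ to $\Lambda_{l+1}$, $l\in\Z/p\Z$, with $p\ge1$. Every cycle contains one whose pieces are distinct.

\begin{lemma}\label{nocycle}
There exist $R>1$ and $r_1\in(0,r_0/R)$ such that, for every $r\le r_1$, there is no cycle of $(r,R)$-excursions.
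\end{lemma}

\begin{proof}
Otherwise there is a sequence of cycles, through fixed distinct pieces $\Lambda_1,\dots,\Lambda_p$, along which $r\to0$ and $R\to\infty$. Below, $O(\cdot)$ refers to this sequence, and we extract subsequences freely.

Join consecutive excursions by $r$-pseudo-orbits inside the pieces. Take the one in $\Lambda_1$ so long that it fills a proportion of the period which tends to $1$. We get a periodic $(L+2)r$-pseudo-orbit $(w_n)$.

The \emph{core} of a piece $\Lambda=\Lambda_l$ is the time interval $[a,b]$ from the end of the incoming excursion to the beginning of the outgoing one. Errors occur only at times $a\le n<b$. Each core lies in a visit $V$ of $(w_n)$ to $U$. By (S1), there is an orbit segment $(z_n)_{n\in V}$ with $d(z_n,w_n)\le C_1r$. We will switch from $w$ to $z$ before the core, and back to $w$ after it.

\paragraph{Estimates on the room.}
For each fixed $A\ge1$, the following hold far enough in the sequence.
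\begin{itemize}
\item[(F1)] If $d(w_n,\Lambda)\le Ar$, then $n\in V$ (modulo the period), and $n$ is within a bounded distance $N(A)$ of the core.
\item[(F2)] If $n\ne n'$ belong to $V$ and $d(w_n,w_{n'})\le Ar$, then $\Delta(w_n)\le CAr$.
\end{itemize}
In (F1), $n\in V$ because $R>A$ and the pieces are distinct. Then apply \eqref{deep} to the orbit segment between $n$ and the core: its midpoint satisfies $\Delta>r$, so its length is bounded. In (F2), the segment between $n$ and $n'$ closes up into a periodic pseudo-orbit in $U$. It is shadowed by a periodic orbit, which lies in $K$.

Hence there is $N_0$ with the following property.
\begin{itemize}
\item[(F3)] If $n\in V$ is at distance at least $N_0$ from the core and $\Delta(w_n)=O(r)$, then $d(w_n,w_{n'})\ge(2C_1+1)r$ for all $n'\not\equiv n$.
\end{itemize}
Indeed, a time $n'$ violating this is in $V$ by (F1). Then (F2) bounds $\Delta(w_n)/r$ by a universal constant, and (F1) bounds the distance from $n$ to the core.

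\paragraph{The switches.}
Fix $N\ge N_0$. For each core we choose a time $a'\le a$, and we put $y_n=z_n$ for $a'\le n\le b+N$. Elsewhere we put $y_n=w_n$. The only errors of $(y_n)$ are at the times $a'-1$ and $b+N$, and $d(y_n,w_n)\le C_1r$ for all $n$.

Since $\Delta(w_{b+n})\le L^nr$, the visit $V$ contains $[b,b+2N+2]$. By (S2), the error at time $b+N$ is at most $C\lambda^Nr$. By (F3), the room at this time is at least $r$.

If $\Delta(w_{a-2N})=O(r)$, then $V\supset[a-2N,a]$, and we take $a'=a-N$. For the same reasons, the error at time $a'-1$ is at most $C\lambda^Nr$ and the room is at least $r$.

Otherwise the orbit lands near $\Lambda$ abruptly: there is $a'\in(a-2N,a]$ such that
\[\Delta(w_{a'})=O(r)\qquad\text{and}\qquad\Delta(w_{a'-1})/r\to\infty.\]
The error at time $a'-1$ is at most $C_1r$. We claim that the room at this time, divided by $r$, tends to infinity. Suppose that $d(w_n,w_{a'-1})=O(r)$. Then $\Delta(w_n)/r\to\infty$ and $d(w_{n+1},\Lambda)=O(r)$. By (F1), $n+1$ is within a bounded distance of $[a,b]$. If $n\ge a'$ we would have $\Delta(w_n)=O(r)$. If $n+1<a'$ we would have $\Delta(w_{a'-1})=O(r)$. So $n=a'-1$, which proves the claim.

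\paragraph{Conclusion.}
By (P1), $(y_n)$ is eventually an orbit of a map $C\lambda^N$-close to $f$. Letting $N\to\infty$, we find maps $g_k\to f$ with periodic orbits which are not contained in $U$, and whose periodic measures tend to a measure $\mu$ carried by $\arr{\Lambda_1}$. We may assume that these orbits all have the same index $i$, so that $\mu\in\mc M_i$.

Let $i_1$ be such that $\Lambda_1\subset K_{i_1}$. By Proposition \ref{split} and Birkhoff's theorem, $E_i$ is contracted along some orbit in $\Lambda_1$. There $E_i\subset E^s$, so $i\ge i_1$. Likewise $F_i$ is expanded along some orbit in $\Lambda_1$. There $F_i\cap E^s=0$, so $i\le i_1$. By Lemma \ref{cont}, the periodic orbits are eventually contained in $U$. This is a contradiction.
\end{proof}

\subsection{Counting the visits}

We prove $(i)$. Consider an orbit segment with $\nu$ visits. Let $\nu(r)$ be the number of those during which $\min\Delta\le r$, and let $r\le r_1$.

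Between two consecutive such visits, there is either an $(r,R)$-excursion or a visit with $r<\min\Delta\le Rr$. The first alternative cannot occur $s$ times in a row, for some piece would be repeated and we would get a cycle. So $\nu(Rr)\ge\nu(r)+\lfloor(\nu(r)-1)/s\rfloor$, which gives
\[\nu(Rr)-s\ge(1+1/s)\big(\nu(r)-s\big).\]
By iteration, $\nu(R^{-k}r_1)\le s+(1+1/s)^{-k}\nu$ for every $k\ge0$. By \eqref{deep}, a visit of length at least $\ell$ satisfies $\min\Delta\le C\lambda^{\ell/2}$. This proves $(i)$.

\subsection{Chain recurrent points}

We prove $(ii)$. By the assumption and \eqref{deep}, every forward orbit converges to a piece. Suppose that $x\in\mc R(f)\setminus\overline U$. Let $Z$ be a Hausdorff limit of periodic $\delta$-pseudo-orbits through $x$, with $\delta\to0$. It is compact and $f(Z)\subset Z$, so it meets some piece.

Let $\Lambda$ be any piece which meets $Z$. Follow each pseudo-orbit from a point closest to $\Lambda$ until it first leaves $U$. The time this takes tends to infinity. In the limit we get a bi-infinite orbit $\ul z$ in $Z$, with $z_0\notin U$, whose past stays in the part of $\overline U$ around $\Lambda$. By \eqref{deep}, its past converges to $\Lambda$. Its future converges to a piece $\Lambda'$, which meets $Z$.

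Only finitely many points of $\ul z$ lie between its first and its last visits. None of them is in $K$, since $K$ is forward invariant. So $\ul z$ contains an $(r,R)$-excursion from $\Lambda$ to $\Lambda'$ for every small $r$. Repeating the argument from $\Lambda'$, we obtain a cycle after at most $s$ steps. This contradicts Lemma \ref{nocycle}.\qed

\end{document}
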